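\documentclass[12pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{times}
\usepackage{enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{defn}{Definition}
\newtheorem*{mainthm}{Main Theorem}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\qf}[1]{\langle #1\rangle}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}
\title{A Hasse--Minkowski theorem for function fields of surfaces over finite fields}
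\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be the function field of a surface over a finite field of odd characteristic. We show that a quadratic form of dimension at least $7$ over $K$ is isotropic if it is isotropic over the completion of $K$ at every divisorial valuation. The bound is sharp for every such $K$, since the statement fails in dimensions $4$, $5$ and $6$. As corollaries we obtain the Hasse principle for the smooth loci of possibly singular intersections of two quadrics in $\PP^n$, $n\geq 6$, over global function fields of odd characteristic, and a local-global principle for divisibility in $H^3(K,\mu_2)$ by an arbitrary class in $H^2(K,\mu_2)$.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
By the theorem of Hasse and Minkowski, a quadratic form over a global field is isotropic as soon as it is isotropic over every completion. The study of this principle over fields of higher dimension goes back to Witt (\cite{witt}), who found counterexamples of small dimension over function fields of curves over number fields. Positive results came much later. Building on the patching method of Harbater, Hartmann, Krashen (\cite{hhk}), Colliot-Th\'el\`ene, Parimala, Suresh (\cite{ctps}) proved the principle in dimension $\geq 3$ for function fields of curves over non-dyadic complete discretely valued fields. Hu (\cite{hu}) obtained related results for two-dimensional henselian domains. In both situations the base is local. Without such a base the known results are mostly negative. For instance, Auel and Suresh (\cite{as}) showed that over a complex function field in $d\geq 2$ variables the principle fails in dimension $2^d$, the largest dimension in which anisotropic forms exist.

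Let $K$ be the function field of a surface over a finite field of odd characteristic. These are the two-dimensional global fields of odd characteristic in the sense of Kato (\cite{kato}). A valuation of $K$ is \emph{divisorial} if it is defined by a curve on some smooth projective model of $K$. We call a quadratic form over $K$ \emph{locally isotropic} if it is isotropic over the completion $K_v$ for every divisorial valuation $v$. We consider the following question (see \cite{auel} and \cite{parimala} for the problem over general function fields):

\smallskip
\emph{In which dimensions is every locally isotropic quadratic form over $K$ isotropic?}
\smallskip

Where the principle holds, it reduces isotropy over $K$ to finitely many questions over global fields. It also has consequences for rational points, because by the Amer--Brumer theorem two quadratic forms $f,g$ over a field $F$ have a common zero if and only if $f+tg$ is isotropic over $F(t)$.

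Since $K$ is a $C_3$-field, every form of dimension $\geq 9$ is isotropic, so the question concerns dimensions up to $8$. For Pfister neighbors of dimension $\geq 5$ the principle follows from the vanishing of unramified $H^3$ (\cite{ctss}, \cite{kato}). The closest earlier result is a theorem of Parimala and Suresh (Theorem 1.1 in \cite{ps16}): a class in $H^3$ that is locally divisible by a given \emph{symbol} in $H^2$ is globally divisible by it. This covers $8$-dimensional forms of trivial discriminant whose Clifford invariant is a quaternion class. On the side of pencils, Tian (\cite{tian}) proved the Hasse principle for smooth intersections of two quadrics in $\PP^n$, $n\geq 5$, over global function fields of odd characteristic. For smaller sets of valuations there are counterexamples due to Cassady (\cite{cassady}). As far as we know, the question for general forms of dimension $7$ and $8$ was open for every $K$, including the rational function field. We prove the following.

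\begin{mainthm}
Let $K$ be the function field of a surface over a finite field of odd characteristic.
\begin{enumerate}[(i)]
\item Every locally isotropic quadratic form of dimension $\geq 7$ over $K$ is isotropic.
\item In each of the dimensions $4$, $5$ and $6$ there is an anisotropic quadratic form over $K$ that is locally isotropic.
\end{enumerate}
\end{mainthm}

The substance of the theorem is part (i). Part (ii) is in the spirit of Witt's example and of the known intersections of two quadrics that violate the Hasse principle (\cite{bsd}, \cite{ctssd}). Dimensions $2$ and $3$ are covered by known results (Remark \ref{rmk:small}). We do not settle the analogous question for function fields of curves over number fields, where the period-index bound used below is not available.

Here is the idea of the proof of (i). After passing to a suitable hyperplane we may assume that the form $q$ has dimension $7$. By a theorem of Lieblich, its Clifford invariant is that of a $6$-dimensional form $\psi$ of trivial discriminant. The isotropy of $q$ then amounts to finding a \emph{value} of $\psi$ for which a certain class in $H^3(K,\mu_2)$ vanishes. This vanishing can be tested at the closed points of a model of $K$, and it is automatic outside a set $T$ of closed points lying on a divisor $B$. The set $T$ is usually infinite, but it is contained in an affine open subset of the model. It is therefore enough to construct the required vector on $B$, where strong approximation and class field theory apply. The use of Kato's theorem to prove isotropy goes back to Parimala and Suresh (\cite{ps98}). Our treatment of the nodes of $B$ follows ideas of Saltman (\cite{saltman}) and of \cite{ps16}.

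\section{Notations}
All fields have characteristic $\neq 2$, and quadratic forms are non-degenerate unless stated otherwise. For a field $M$, we write $W(M)$ for the Witt ring, $I^n(M)$ for the $n$-th power of its fundamental ideal, and $c\colon I^2(M)\to\Br(M)$ for the Clifford invariant. The hyperbolic plane is $\HH$, and $\pf{a}=\qf{1,-a}$, $\pf{a,b}=\pf a\otimes\pf b$. An \emph{Albert form} is a $6$-dimensional form in $I^2(M)$. A \emph{similarity factor} of a form $\psi$ is a scalar $\mu$ with $\mu\psi\simeq\psi$.

Throughout, $K$ is as in the Main Theorem and $k$ is its field of constants. A \emph{model} is a smooth projective surface $X$ over $k$ with function field $K$. For a prime divisor $D$ on $X$, let $v_D$, $K_D$ and $\kappa(D)$ be its valuation, the completion of $K$ and the residue field. Note that $\kappa(D)$ is a global field. For a closed point $x\in X$, let $\cO_x$ be the local ring, $\kappa(x)$ its residue field, $\widehat\cO_x$ its completion and $K_x$ the fraction field of $\widehat\cO_x$. If $x$ is a smooth point of $D$, then $K_{x,D}$ is the completion of $K_x$ along $D$. It contains $K_D$, and its residue field is the local field $\kappa(D)_x$.

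\section{Outline of the proof of the Main Theorem}\label{sec:outline}
The proof consists of three statements.

\begin{thm}\label{thm:eight}
An anisotropic, locally isotropic form of dimension $8$ over $K$ has a locally isotropic subform of dimension $7$.
\end{thm}
\begin{proof}
See \S\ref{sec:eight}.
\end{proof}

\begin{thm}\label{thm:seven}
A locally isotropic form of dimension $7$ over $K$ is isotropic.
\end{thm}
\begin{proof}
See \S\ref{sec:seven}.
\end{proof}

\begin{prop}\label{prop:examples}
There are anisotropic, locally isotropic forms of dimensions $4$, $5$ and $6$ over $K$.
\end{prop}
\begin{proof}
See \S\ref{sec:examples}.
\end{proof}

Together with the isotropy of all forms of dimension $\geq 9$, these give the Main Theorem. By Lemma \ref{lem:finite} below, local isotropy need only be checked at finitely many explicit valuations.

We record two consequences. Over number fields, the first is due to Colliot-Th\'el\`ene, Sansuc, Swinnerton-Dyer (\cite{ctssd}) for $n\geq 8$, to Heath-Brown (\cite{hb}) and Molyakov (\cite{molyakov}) for $n=7$, and to Wei (\cite{wei}) for $n=6$. Over function fields the case of smooth $Y$ is due to Tian (\cite{tian}).

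\begin{cor}
Let $F$ be a global function field of odd characteristic. Let $Y\subset\PP^n_F$, $n\geq 6$, be a geometrically integral complete intersection of two quadrics that is not a cone. If $Y$ has a smooth point over every completion of $F$, then it has a smooth $F$-point.
\end{cor}
\begin{proof}
Let $Y$ be given by $f=g=0$ and put $K=F(t)$. We claim that $f+tg$ has a non-trivial zero over $K$. This is clear if it is degenerate, so assume that it is not. Let $v$ be a divisorial valuation of $K$. If $v$ is non-trivial on $F$, then $K_v$ contains a completion of $F$, so $f+tg$ is isotropic over $K_v$. Otherwise $v$ corresponds to a member $f'$ of the pencil, defined over a finite extension $F'$ of $F$. A smooth point of $Y$ is a smooth point of the quadric $f'=0$. By the Hasse--Minkowski theorem this quadric has a smooth $F'$-point, which lifts to a zero of $f+tg$ over $K_v$. The Main Theorem now gives the claim.

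By the Amer--Brumer theorem (Theorem 17.14 in \cite{ekm}), $Y$ has an $F$-point. If this point is singular, projection from it makes $Y$ birational to a geometrically integral quadric (Proposition 2.1 in \cite{ctssd}). The smooth local points of $Y$ are Zariski dense, so this quadric has smooth points everywhere locally. Hence it is $F$-rational, and $Y(F)$ is Zariski dense.
\end{proof}

The second consequence removes, for coefficients $\mu_2$, the hypothesis in \cite{ps16} that $\alpha$ be a symbol.

\begin{cor}
Let $\alpha\in H^2(K,\mu_2)$ and $\zeta\in H^3(K,\mu_2)$. If $\zeta_{K_v}\in\alpha\cup H^1(K_v,\mu_2)$ for every divisorial valuation $v$, then $\zeta\in\alpha\cup H^1(K,\mu_2)$.
\end{cor}
\begin{proof}
We use the facts recalled in \S\ref{sec:facts}. Choose an Albert form $\psi$ with $c(\psi)=\alpha$ and $\theta\in I^3(K)$ with $e_3(\theta)=\zeta$. Let $\varphi$ be the anisotropic form in the class $\psi-\theta$. Since $I^4(K_v)=0$, the hypothesis says that $\varphi_{K_v}$ is Witt equivalent to a scalar multiple of $\psi_{K_v}$. The Main Theorem gives $\dim\varphi\leq 6$. As $c(\varphi)=\alpha$, we get $\varphi=\lambda\psi$ in $W(K)$ for some $\lambda\in K^*$. Hence $\theta=\pf\lambda\psi$ and $\zeta=\alpha\cup(\lambda)$.
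\end{proof}

\begin{rmk}\label{rmk:small}\normalfont
Let $X$ be a model. In dimension $2$ the principle holds. Indeed, a quadratic extension split at every curve is \'etale over $X$ and split at every closed point, so it is trivial by Chebotarev's theorem. In dimension $3$ the principle holds if and only if $\Br(X)$ has no $2$-torsion. The reason is that the classes of order $2$ split by every $K_v$ are those in $\Br(X)$, and these are quaternion classes by \cite{lieblich08}.
\end{rmk}

The remaining sections are arranged as follows. In \S\ref{sec:prelim} we collect the results that we use from the literature, together with some facts on forms with normal crossings. Theorem \ref{thm:eight} is proved in \S\ref{sec:eight}. In \S\ref{sec:ext} we extend sections of a vector bundle from a divisor to the surface without creating poles on a given infinite set. This is applied twice in \S\ref{sec:seven} to prove Theorem \ref{thm:seven}. The examples are in \S\ref{sec:examples}.

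\section{Preliminaries}\label{sec:prelim}
\subsection{Quadratic forms and Galois cohomology}\label{sec:facts}
We use the following standard facts, mostly without comment. See \cite{lam}, \cite{ekm}, \S16 in \cite{kmrt}, and \cite{ovv}.
\begin{enumerate}[(1)]
\item Let $M$ be a complete discretely valued field with uniformizer $\pi$ and residue characteristic $\neq 2$. A diagonal form over $M$ can be written as $q_0\perp\pi q_1$, where the $q_i$ have unit entries. The reductions of $q_0$ and $q_1$ are its \emph{first} and \emph{second residue forms}. Its Witt index is the sum of their Witt indices (Springer).
\item Forms of dimension $\geq 3$ over a finite field are isotropic. Over a local or global field of positive characteristic, forms of dimension $\geq 5$ are isotropic. In particular, over such a field forms of dimension $\geq 4$ represent $1$, and $I^3=0$. We also have $I^4(K)=0$ and $I^4(K_v)=0$.
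\item The kernel of $c$ is $I^3$ (Merkurjev), and there is a natural isomorphism $e_3\colon I^3/I^4\to H^3(-,\mu_2)$ (Merkurjev--Suslin, Rost). A class in $I^3$ represented by a form of dimension $<8$ is zero (Arason--Pfister).
\item A Brauer class of period dividing $2$ and index dividing $4$ is the Clifford invariant of an Albert form (Albert). Albert forms with the same Clifford invariant are similar (Jacobson).
\end{enumerate}
The two global results that we need are the following.

\begin{thm}[Lieblich, Theorem 1.1 in \cite{lieblich15}]\label{thm:lieblich}
Every class of period $2$ in $\Br(K)$ has index dividing $4$.
\end{thm}

\begin{thm}[\cite{ctss}, Theorem 0.7 in \cite{kato}]\label{thm:kato}
For any model $X$, the residue map
\[
H^3(K,\mu_2)\longrightarrow\bigoplus_{D\subset X}H^2(\kappa(D),\mu_2)
\]
is injective.
\end{thm}

We apply the second one in the following form.

\begin{lem}\label{lem:points}
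Let $X$ be a model and $\xi\in I^3(K)$. If $\xi$ vanishes in $W(K_x)$ for every closed point $x\in X$, then $\xi=0$.
\end{lem}
\begin{proof}
Let $D$ be a prime divisor and let $y$ be a place of $\kappa(D)$, centered at $x\in D$. By excellence the completion of $\cO_{D,x}$ is reduced, and $y$ corresponds to one of its branches. So there is a height one prime of $\widehat\cO_x$ above $D$ with ramification index $1$ and residue field $\kappa(D)_y$. Taking the residue at this prime shows that the residue of $e_3(\xi)$ at $D$ vanishes over $\kappa(D)_y$. As $y$ is arbitrary, it vanishes over $\kappa(D)$ by the Albert--Brauer--Hasse--Noether theorem. Theorem \ref{thm:kato} gives $e_3(\xi)=0$, and so $\xi\in I^4(K)=0$.
\end{proof}

\subsection{Monomial forms}\label{sec:monomial}
Let $X$ be a model and let $B\subset X$ be a strict normal crossings divisor. A \emph{component} will always mean an irreducible component of $B$, and a \emph{node} is a point lying on two components. At a closed point $x\in X$ choose regular parameters $\pi,\delta$ such that the ideal of $B$ is generated by $1$, $\pi$ or $\pi\delta$.

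\begin{defn}
An element of $K^*$ is \emph{monomial at $x$} if its divisor is supported on $B$ near $x$. A diagonal form is monomial at $x$ if its entries are.
\end{defn}

After removing square factors, a form $q$ that is monomial at $x$ can be written as
\begin{equation}\label{eqn:blocks}
q=\rho_{00}\perp\pi\rho_{10}\perp\delta\rho_{01}\perp\pi\delta\rho_{11},
\end{equation}
where the \emph{blocks} $\rho_{ij}$ are diagonal with entries in $\cO_x^*$. We call a block isotropic if its reduction over $\kappa(x)$ is isotropic. Let $i_x(q)$ be the sum of the Witt indices of the four reductions. By resolution of singularities, for any finite set of diagonal forms there is a pair $(X,B)$ on which they are monomial at every point.

\begin{lem}\label{lem:monomial}
Let $q$ be monomial at $x$.
\begin{enumerate}[(i)]
\item The Witt index of $q$ is $i_x(q)$ over $K_x$, and also over $K_{x,D}$ for each component $D$ through $x$.
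\item The Witt index of $q$ is at least $i_x(q)$ over $K_v$, for each divisorial valuation $v$ centered at $x$.
\item If $x$ is not a node, then $\dim q-2i_x(q)\leq 4$.
\end{enumerate}
\end{lem}
\begin{proof}
The lower bounds in (i) and (ii) follow from Hensel's lemma applied to each block. The upper bounds follow by applying Springer's theorem twice over the completion of $K_x$ along $\pi$ or $\delta$. In (iii) there are at most two non-zero blocks, and $\kappa(x)$ is finite.
\end{proof}

\begin{lem}\label{lem:finite}
Let $q$ be monomial at every point, with $\dim q\geq 5$. Suppose that $q$ is isotropic over $K_D$ for every component $D$. Then $i_x(q)\geq 1$ for every closed point $x$, and $q$ is locally isotropic.
\end{lem}
\begin{proof}
The first assertion follows from Lemma \ref{lem:monomial}(i) at nodes and from Lemma \ref{lem:monomial}(iii) elsewhere. A divisorial valuation is centered at a closed point, at a component, or at a curve not contained in $B$. In the first case apply Lemma \ref{lem:monomial}(ii). In the last case the first residue form has dimension $\geq 5$.
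\end{proof}

\subsection{Approximation over global fields}
Let $\kappa$ be a global function field. We need strong approximation for affine quadrics, and a substitute for it in dimension two.

\begin{thm}[104:3 in \cite{omeara}]\label{thm:strong}
Let $\rho$ be a form of dimension $\geq 4$ over $\kappa$, and let $y_0$ be a place at which $\rho$ is isotropic. Then the $\kappa$-points of the affine quadric $\rho=1$ are dense in its adelic points away from $y_0$.
\end{thm}

\begin{lem}\label{lem:idele}
Let $E$ be a quadratic \'etale $\kappa$-algebra. Let $S\subset S'$ be sets of places of $\kappa$ such that $S$ is finite and every place in $S'\setminus S$ is inert in $E$. For $y\in S'$ let $z_y\in(E\otimes\kappa_y)^*$, and assume that $z_y$ is a unit for almost all $y$. Then there is $z\in E^*$ such that $z/z_y$ is a unit for all $y\in S'$ and is as close to $1$ as we wish for $y\in S$.
\end{lem}
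\begin{proof}
If $E$ is split, then $S'=S$ and weak approximation applies. Suppose that $E$ is a field, with id\`ele group $J$. Let $J_0\subset J$ consist of the id\`eles that are units above $S'$ and lie in prescribed open subgroups above $S$. The subgroup $J_0$ is open. It contains $(E\otimes\kappa_y)^*$ for every split place $y\notin S$, and hence an id\`ele of non-zero degree. So $E^*J_0$ is open of finite index in $J$, and it corresponds to a finite abelian extension of $E$. Every prime of $E$ above a split place outside $S$ splits completely in this extension. These primes have Dirichlet density $1$ in $E$, so the extension is trivial and $J=E^*J_0$.
\end{proof}

\section{Reduction to dimension seven}\label{sec:eight}
\noindent\emph{Proof of Theorem \ref{thm:eight}.}
Let $q$ be anisotropic and locally isotropic of dimension $8$. Choose $(X,B)$ on which $q$ is monomial at every point. By Lemma \ref{lem:finite}, $i_x(q)\geq 1$ for all $x$. Call $x$ \emph{critical} if $i_x(q)=1$. Critical points are nodes by Lemma \ref{lem:monomial}(iii), so there are finitely many of them.

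Let $v$ be a divisorial valuation centered at a non-critical closed point or at a curve not contained in $B$. Then $q$ has Witt index $\geq 2$ over $K_v$, so every hyperplane is isotropic over $K_v$. We deal with the other valuations by constructing two planes in $K^8$.

For each component $D$ choose a hyperbolic pair over $K_D$. Approximating these pairs simultaneously, we get a plane $\Pi_1\subset K^8$ that is isotropic over every such $K_D$.

Next, for each component $D$ choose $\epsilon_D\in\{0,1\}$ such that the entries of $q$ with $v_D\equiv\epsilon_D \pmod 2$ form an isotropic form over $K_D$. Let $x\in D\cap D'$ be critical, where $D$ and $D'$ are given by $\pi$ and $\delta$. Exactly one block $\rho_{ij}$ in (\ref{eqn:blocks}) is isotropic. Lemma \ref{lem:monomial}(i), applied to the subforms chosen for $D$ and $D'$, shows that $(i,j)=(\epsilon_D,\epsilon_{D'})$.

Let $R$ be the semi-local ring of $X$ at the critical points. It is factorial, so each component $D$ through a critical point has an equation $\pi_D\in R$. Multiply $q$ by $\prod\pi_D^{\epsilon_D}$ and remove square factors from the entries. We obtain a form on $R^8$ whose reduction at each critical point is the sum of a zero form and a non-zero multiple of the isotropic block. By the Chinese remainder theorem there are two vectors in $R^8$ that reduce to a hyperbolic pair at every critical point. By Hensel's lemma, the plane $\Pi_2$ that they span is isotropic over $K_v$ for every $v$ centered at a critical point. (If there are no critical points, take $\Pi_2=0$.)

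Any hyperplane containing $\Pi_1+\Pi_2$ is therefore locally isotropic. It is non-degenerate because $q$ is anisotropic. \qed

\section{Extension of sections from $B$ to $X$}\label{sec:ext}
Let $(X,B)$ be as in \S\ref{sec:monomial}. The set $T$ in the next statement may be infinite, and the finiteness of $k$ is used in the proof.

\begin{prop}\label{prop:ext}
Let $T$ be a set of closed points of $B$ that omits infinitely many closed points of each component. Let $\cE$ be a vector bundle on $X$. For each component $D$, let $s_D$ be a rational section of $\cE|_D$ that is regular on $T\cap D$. Assume that $s_D(x)=s_{D'}(x)$ for every node $x\in T\cap D\cap D'$. Then there is a rational section $s$ of $\cE$, regular on $T$ and at the generic points of $B$, with $s|_D=s_D$ for all $D$.
\end{prop}
\begin{proof}
On each component $D$ choose a closed point $y_D\notin T$ that is not a node. Let $\Sigma$ be the finite set consisting of the $y_D$, the poles of the $s_D$, and the nodes outside $T$. It is disjoint from $T$. Since $B$ has normal crossings, the $s_D$ glue to a section of $\cE$ over $B\setminus\Sigma$. Sections extend from a closed subscheme of an affine scheme, so it suffices to find an affine open $U\subset X$ with $U\cap B=B\setminus\Sigma$.

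Let $\cL$ be an ample line bundle on $X$, let $Z_0$ be an effective Cartier divisor on $B$ with support $\Sigma$, and let $N=\prod_D\deg y_D$. For a large multiple $m$ of $N$, the numbers
\[
n_D=\frac{m\deg(\cL|_D)-N\deg(Z_0|_D)}{\deg y_D}
\]
are positive integers. Put $Z=NZ_0+\sum n_Dy_D$. Then $\cL^m|_B(-Z)$ has degree zero on every component, so it lies in the finite group $\Pic^0_{B/k}(k)$. After multiplying $m$ and $Z$ by a suitable integer, we may assume that
\[
\cL^m|_B\simeq\cO_B(Z)\qquad\text{and}\qquad H^1(X,\cL^m(-B))=0.
\]
The section of $\cL^m|_B$ with divisor $Z$ then lifts to $X$. Let $U$ be the locus where the lift does not vanish.
\end{proof}

\section{Proof of Theorem \ref{thm:seven}}\label{sec:seven}
Let $q$ be locally isotropic of dimension $7$. After scaling we may assume that $\det q=1$. Then
\[
\varphi:=q\perp\qf1
\]
lies in $I^2(K)$. Put $\alpha=c(\varphi)$. By Theorem \ref{thm:lieblich} there is an Albert form $\psi=\qf{c_1,\dots,c_6}$ with $c(\psi)=\alpha$. For every $\lambda\in K^*$ we have $\varphi-\lambda\psi\in I^3(K)$. It is enough to find $w\in K^6$ with $\psi(w)\neq 0$ and
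\begin{equation}\label{eqn:goal}
\varphi=\psi(w)\,\psi\quad\text{in }W(K).
\end{equation}
Indeed, $\psi(w)\psi\simeq\qf1\perp q'$ with $\dim q'=5$, and (\ref{eqn:goal}) then says that $q$ is Witt equivalent to $q'$. We are free to replace $\psi$ by a scalar multiple. Residue forms of multiples of $\psi$ are always taken with respect to the given diagonalization.

\subsection{Choice of the model}
Choose $(X,B)$ on which $q$ and $\psi$ are monomial at every point. The class $\alpha_{K_x}$ is a sum of symbols with monomial entries, and a symbol with two unit entries is trivial over $K_x$. Hence $\alpha_{K_x}=0$ for $x\notin B$. At a smooth point of $B$ we have $\alpha_{K_x}=(u,\pi)$ with $u\in\cO_x^*$. At a node,
\[
\alpha_{K_x}=(u_1,\pi)+(u_2,\delta)+\epsilon(\pi,\delta),\qquad u_1,u_2\in\cO_x^*,\quad\epsilon\in\{0,1\}.
\]
If $\epsilon=1$, this is $(u_1\delta,u_2\pi)$. If $\epsilon=0$ and one of the $u_i$ is a square in $K_x$, it is $(u_1,\pi)$ or $(u_2,\delta)$. In the remaining case it is $(u_1,\pi\delta)$, and $x$ is a chilly point in the terminology of \cite{saltman}. We blow up the nodes of this last kind and replace $B$ by its reduced total transform. At the two new nodes above $x$, the class becomes $(u_1,\pi/\delta)$ and $(u_1,\delta/\pi)$.

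So at every node we may assume that $\alpha_{K_x}=(a,u\pi)$ or $(a,u\delta)$, with $a\in K^*$ and $u\in\cO_x^*$. Then $\psi_{K_x}$ is similar to $\HH\perp\pf{a,u\pi}$ or $\HH\perp\pf{a,u\delta}$. The values of a Pfister form are similarity factors, so we obtain:
\begin{enumerate}
\item[($*$)] At every node $x$, the form $\psi_{K_x}$ has a similarity factor in $\cO_x^*\pi$ or in $\cO_x^*\delta$.
\end{enumerate}

For a component $D$, let $a_D\in\kappa(D)^*/\kappa(D)^{*2}$ be the residue of $\alpha$, and let $E_D$ be the quadratic \'etale algebra $\kappa(D)[\sqrt{a_D}]$. Call $D$ \emph{ramified} if $a_D\neq 1$. Both residue forms at $D$ of any multiple of $\psi$ have even dimension and signed discriminant $a_D$. In particular they have dimension $2$ or $4$ when $D$ is ramified. Put
\[
T=\{x\in X\text{ closed}\mid\alpha_{K_x}\neq 0\}.
\]
The description of $\alpha_{K_x}$ above shows two things. Every point of $T$ lies on a ramified component. A point of a component $D$ that is not a node lies in $T$ if and only if it is inert in $E_D$. Thus $T$ satisfies the hypothesis of Proposition \ref{prop:ext} by Chebotarev's theorem, and $T\cap D$ consists of nodes when $D$ is not ramified.

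If $x\notin T$, then $\psi$ and $\varphi$ lie in $I^3(K_x)$, and $\varphi_{K_x}$ is isotropic by Lemma \ref{lem:finite}. Therefore
\begin{equation}\label{eqn:outside}
\varphi=\psi=0\quad\text{in }W(K_x)\qquad\text{for }x\notin T.
\end{equation}

\subsection{Local solutions}
\begin{lem}\label{lem:norm}
Let $D$ be a component, and let $M$ be $K_D$ or $K_{x,D}$, with residue field $\overline M$. A unit $u$ of $M$ is a similarity factor of $\psi_M$ if and only if its residue $\bar u$ is a norm from $E_D\otimes\overline M$.
\end{lem}
\begin{proof}
Both residue forms of $\psi$ are congruent to $\pf{a_D}$ modulo $I^2(\overline M)$, and $I^3(\overline M)=0$. So both residue forms of $\pf u\otimes\psi$ are Witt equivalent to $\pf{\bar u,a_D}$.
\end{proof}

\begin{lem}\label{lem:generic}
For each component $D$ there is $\lambda_D\in K_D^*$ such that $\varphi=\lambda_D\psi$ in $W(K_D)$ and, if $D$ is ramified, the first residue form of $\lambda_D\psi$ represents $1$.
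\end{lem}
\begin{proof}
Write $q_{K_D}\simeq\HH\perp q_D$. Then $q_D\perp\qf1$ is an Albert form with Clifford invariant $\alpha$, so it is isometric to $\lambda_D\psi$ for some $\lambda_D$. Let $D$ be ramified. If $\psi_{K_D}$ is anisotropic, then the first residue form represents $1$ by Springer's theorem, since $\lambda_D\psi$ does. If $\psi_{K_D}$ is isotropic, it is similar to $\HH\perp\tau$ for a $2$-fold Pfister form $\tau$. As $c(\tau)$ has non-trivial residue, $\tau$ represents an element of odd valuation, which is a similarity factor of $\psi_{K_D}$. Multiplying $\lambda_D$ by it if necessary, we arrange that the first residue form has dimension $4$. It then represents $1$.
\end{proof}

Fix such elements $\lambda_D$, and put $m_D=v_D(\lambda_D)$ and $\cM=\cO_X(-\sum_D m_DD)\subset K$. An element of $K$ will be called \emph{admissible at $x$} if it lies in $\cO_x^*$ and, when $x$ is a node, takes the value $1$ at $x$.

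\begin{lem}\label{lem:closed}
Let $x\in T$.
\begin{enumerate}[(i)]
\item There is a generator $\lambda_x$ of $\cM_x$ with $\varphi=\lambda_x\psi$ in $W(K_x)$.
\item Every element admissible at $x$ is a similarity factor of $\psi_{K_x}$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $x$ is not a node, and let $\lambda$ be monomial at $x$. By Lemma \ref{lem:monomial}(iii), the class $\varphi-\lambda\psi\in I^3(K_x)$ is represented by a form of dimension $\leq 4$, so it is zero. This gives (i) and (ii).

Now let $x\in D\cap D'$ be a node, where $D$ and $D'$ are given by $\pi$ and $\delta$. An admissible element is a square in $K_x$, which gives (ii). Modulo squares in $K_{x,D}$, the element $\lambda_D$ equals a monomial $\mu=u\pi^{m_D}\delta^{j}$ with $u\in\cO_x^*$. The monomial form $\varphi\perp-\mu\psi$ is hyperbolic over $K_{x,D}$, hence over $K_x$ by Lemma \ref{lem:monomial}(i). In the same way $\varphi=\mu'\psi$ in $W(K_x)$ for a monomial $\mu'=u'\pi^{i}\delta^{m_{D'}}$. By ($*$), we can change either the exponent $j$ in $\mu$ or the exponent $i$ in $\mu'$ at will. This gives $\lambda_x\in\cO_x^*\pi^{m_D}\delta^{m_{D'}}$.
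\end{proof}

\subsection{Scaling the Albert form}
The next step is a variant of the divisibility theorem of \cite{ps16}, with control of the scalar at all points of $T$.

\begin{prop}\label{prop:scale}
There is $\lambda\in K^*$ with the following properties.
\begin{enumerate}[(i)]
\item For every $x\in T$, $\lambda$ is monomial at $x$ and $\varphi=\lambda\psi$ in $W(K_x)$.
\item For every ramified component $D$, the first residue form of $\lambda\psi$ at $D$ represents $1$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $D$ be a component. The element $\lambda_D$ defines a non-zero rational section $\bar\lambda_D$ of $\cM|_D$. For $x\in T\cap D$, the quotient $\lambda_x/\lambda_D$ is a unit of $K_{x,D}$ and a similarity factor of $\psi$ over this field. By Lemma \ref{lem:norm}, its residue is a norm $N(z_x)$ with $z_x\in(E_D\otimes\kappa(D)_x)^*$. For almost all such $x$, the section $\bar\lambda_D$ generates $\cM|_D$ at $x$ and $x$ is inert, so $z_x$ is a unit.

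Apply Lemma \ref{lem:idele} with $S'=T\cap D$ and with $S$ the set of nodes in $S'$. We get $z\in E_D^*$ such that $s_D=N(z)\bar\lambda_D$ generates $\cM|_D$ at every $x\in T\cap D$, and $s_D(x)=\lambda_x(x)$ if $x$ is a node. By Proposition \ref{prop:ext}, the $s_D$ extend to a rational section $\lambda$ of $\cM$ that is regular on $T$.

For $x\in T$ the quotient $\lambda/\lambda_x$ is admissible at $x$, so (i) follows from Lemma \ref{lem:closed}. The quotient $\lambda/\lambda_D$ is a unit of $K_D$ with residue $N(z)$. By Lemma \ref{lem:norm}, the first residue forms of $\lambda\psi$ and $\lambda_D\psi$ are Witt equivalent. They have the same dimension, so they are isometric. This gives (ii).
\end{proof}

From now on we replace $\psi$ by $\lambda\psi$ and again write $\psi=\qf{c_1,\dots,c_6}$. The pair $(X,B)$ and the set $T$ stay the same. The entries $c_i$ are monomial at the points of $T$.

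\subsection{Construction of the vector}
For a component $D$, let $r_D\in\{0,2,4,6\}$ be the dimension of the first residue form of $\psi$. If $r_D=0$, then $D$ is not ramified. We also have:
\begin{enumerate}
\item[($**$)] If $r_D>0$, the first residue form of $\psi$ at $D$ represents $1$ over $\kappa(D)$.
\end{enumerate}
For ramified $D$ this is Proposition \ref{prop:scale}(ii). For the other components the form is either a hyperbolic plane or of dimension $\geq 4$.

Choose integers $n_{i,D}$ such that $e_{i,D}:=v_D(c_i)-2n_{i,D}$ lies in $\{0,1\}$ if $r_D>0$ and equals $-1$ if $r_D=0$. Put
\[
\cV=\bigoplus_{i=1}^6\cO_X\Big(\sum_Dn_{i,D}D\Big)\subset K^6.
\]
In a local basis of $\cV$ at $x\in T$ adapted to this decomposition, $\psi$ is diagonal with monomial entries, and the $i$-th entry has valuation $e_{i,D}$ along each component $D$ through $x$.

Let $\cW_D\subset\cV|_D$ be the sum of the summands with $e_{i,D}\neq 1$. Its generic fiber carries a non-degenerate form $\bar\psi_D$ over $\kappa(D)$. If $r_D>0$, this is the reduction of $\psi$, that is, the first residue form. If $r_D=0$, it is the $6$-dimensional reduction of $\pi_D\psi$, where $\pi_D$ is a uniformizer at $D$.

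\begin{lem}\label{lem:localvector}
For every $x\in T$ there is $w_x\in\cV\otimes\widehat\cO_x$ such that $\psi(w_x)=1$ and $w_x|_D$ lies in $\cW_D\otimes\widehat\cO_{D,x}$ for each component $D$ through $x$.
\end{lem}
\begin{proof}
Let $D$ be a ramified component through $x$, given by $\pi$. If $x$ is not a node, the entries with $e_{i,D}=0$ form a unimodular form of rank $\geq 2$. Such a form represents $1$ over $\kappa(x)$, hence over $\widehat\cO_x$.

Let $x$ be a node whose second component $D'$ is given by $\delta$. Suppose first that $r_{D'}>0$. In the local basis of $\cV$, the form $\psi$ has the shape (\ref{eqn:blocks}), and it suffices to show that $\rho_{00}$ represents $1$ over $\kappa(x)$. Assume that it does not, so that $\rho_{00}\perp\qf{-1}$ has anisotropic reduction. By ($**$), the form $\rho_{00}\perp\delta\rho_{01}$ represents $1$ over $\kappa(D)_x$. So $\rho_{01}$ is isotropic by Springer's theorem. The same argument along $D'$ shows that $\rho_{10}$ is isotropic. The Albert form $\psi_{K_x}$ then has Witt index $\geq 2$ and is hyperbolic. This contradicts $x\in T$.

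Suppose finally that $r_{D'}=0$. The entries with $e_{i,D}=0$ form a form $\delta^{-1}\rho$ with $\rho$ unimodular. By ($**$) it represents $1$ over $\kappa(D)_x$, so $\rho$ has isotropic reduction. Then $\rho$ contains a hyperbolic plane over $\widehat\cO_x$ and represents $\delta$ over this ring. This gives $w_x$. There is no further condition along $D'$, since $\cW_{D'}=\cV|_{D'}$.
\end{proof}

Note that $\bar\psi_D(w_x|_D)=1$ if $r_D>0$. If $r_D=0$, then $w_x|_D$ is isotropic for $\bar\psi_D$. It is non-zero, since otherwise $\psi(w_x)$ would vanish along $D$.

\begin{lem}\label{lem:curvevector}
For each component $D$ there is a rational section $w_D$ of $\cW_D$, regular on $T\cap D$, with the following properties.
\begin{enumerate}[(i)]
\item $w_D(x)=w_x(x)$ at every node $x\in T\cap D$.
\item If $r_D=0$, then $\bar\psi_D(w_D)=0$.
\item If $D$ is ramified, then $\bar\psi_D(w_D)$ is a unit at every $x\in T\cap D$, with value $1$ if $x$ is a node.
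\end{enumerate}
\end{lem}
\begin{proof}
A vector over $\kappa(D)$ that is close to $w_x|_D$ is regular at $x$ and has the value $w_x(x)$ there. There are four cases.

\emph{$D$ is not ramified and $r_D>0$.} The set $T\cap D$ is finite, and we use weak approximation in a vector space.

\emph{$r_D=0$.} Again $T\cap D$ is finite. The $6$-dimensional form $\bar\psi_D$ is isotropic over $\kappa(D)$. Its non-zero isotropic vectors form a smooth rational variety, on which we use weak approximation.

\emph{$D$ is ramified and $r_D=4$.} The form $\bar\psi_D$ is isotropic at almost all places, hence at some $y_0\notin T$. Consider the adelic point of $\bar\psi_D=1$ that equals $w_x|_D$ at $x\in T\cap D$ and equals a fixed rational solution at the other places. By Theorem \ref{thm:strong} there is a rational solution $w_D$ of $\bar\psi_D=1$ that is regular on $T\cap D$ and close to $w_x|_D$ at the nodes.

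\emph{$D$ is ramified and $r_D=2$.} By ($**$) we can identify the generic fiber of $\cW_D$ with $E_D$ in such a way that $\bar\psi_D$ is the norm. Let $S'=T\cap D$. Let $S\subset S'$ consist of the nodes and of the finitely many points at which $\cW_D$ differs from the maximal order of $E_D$. Put $z_x=w_x|_D$. For $x\in S'\setminus S$ this element has norm $1$ at an inert place, so it is a unit. The element $w_D=z$ given by Lemma \ref{lem:idele} has the required properties.
\end{proof}

\noindent\emph{Proof of Theorem \ref{thm:seven}.}
If $T$ is empty, choose any $w$ with $\psi(w)\neq 0$. Otherwise, Lemma \ref{lem:curvevector}(i) and Proposition \ref{prop:ext} give a rational section $w$ of $\cV$, regular on $T$, with $w|_D=w_D$ for all components $D$.

Let $x\in T$. Near $x$ the function $\psi(w)$ can have only simple poles, and only along components with $r_D=0$. Lemma \ref{lem:curvevector}(ii) excludes these poles, so $\psi(w)\in\cO_x$. The restriction of $\psi(w)$ to a ramified component $D$ through $x$ is $\bar\psi_D(w_D)$. By Lemma \ref{lem:curvevector}(iii), $\psi(w)$ is admissible at $x$, and in particular non-zero. Lemma \ref{lem:closed}(ii) and Proposition \ref{prop:scale}(i) now give
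\[
\psi(w)\,\psi=\psi=\varphi\quad\text{in }W(K_x).
\]
By (\ref{eqn:outside}) the same holds for $x\notin T$. Hence the class $\varphi-\psi(w)\psi\in I^3(K)$ vanishes over every $K_x$, and it is zero by Lemma \ref{lem:points}. This is (\ref{eqn:goal}). \qed

\section{Proof of Proposition \ref{prop:examples}}\label{sec:examples}
\subsection{Reduction to the rational function field}
As in \cite{as}, we use a rational subfield of odd index. By Riemann--Roch, a function field in one variable with a place of odd degree has a function whose polar divisor is an odd multiple of that place. It is therefore an extension of odd degree of a rational function field.

By the Lang--Weil estimates, a model $X$ has a closed point of odd degree. Let $Z$ be a curve through this point that is smooth there. Choose $\bar s\in\kappa(Z)$ with $[\kappa(Z):k(\bar s)]$ odd, and lift it to $s\in K$. Then $v_Z$ is a place of odd degree of $K/k(s)$, so $[K:k(s,t)]$ is odd for some $t$. Anisotropic forms stay anisotropic in extensions of odd degree (Springer). Putting $F=k(s)$, it thus suffices to find anisotropic forms over $F(t)$ that are isotropic over the completion $F(t)_v$ at every discrete valuation $v$.

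Choose $a,b\in F^*$ independent modulo squares. By Chebotarev's theorem there are places $\fp_1,\fp_2$ of $F$ at which $a$ and $b$ are units and $b$ is not a square, such that $a$ is a square at $\fp_1$ and $ab$ is a square at $\fp_2$. Let $\beta$ be the quaternion algebra ramified exactly at $\fp_1$ and $\fp_2$. It is split by $F(\sqrt b)$, so $\beta=(b,\mu)$ for some $\mu\in F^*$.

\subsection{Dimensions five and six}
Put $P=t^2-b$ and
\[
q_6=\qf{1,-a}\perp\mu\qf{1,-b}\perp-P\qf{1,-ab},\qquad q_5=\qf{1,-a}\perp\mu\qf{1,-b}\perp\qf{-P}.
\]
Since $q_5$ is a subform of $q_6$, it suffices to show that $q_5$ is isotropic over every $F(t)_v$ and that $q_6$ is anisotropic.

Suppose that $v$ induces a place $\fp$ of $F$. If $\fp=\fp_1$, then $\qf{1,-a}$ is isotropic. Otherwise $q_5$ contains the isotropic form $\qf{1,-b,-P}$ over $F(t)_v$, because $\qf{1,-a}\simeq\qf{1,-b}$ at $\fp_2$ and $\mu\qf{1,-b}\simeq\qf{1,-b}$ at the remaining places. Suppose that $v$ is trivial on $F$. If $v(P)$ is odd, then $b$ is a square in $F(t)_v$. If $v(P)$ is even, the first residue form has dimension $5$. So $q_5$ is isotropic in all cases.

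By homogenizing $P$, we view $q_6$ as an $\cO$-valued form on the bundle $\cE=\cO^4\oplus\cO(-1)^2$ over $\PP^1$. Let $y$ be a closed point of odd degree of $\PP^1$ over $F_{\fp_i}$, with residue field $L$. Then $\beta_L$ is not split, and both $-1$ and the value of $P$ at $y$ are non-zero norms from $L(\sqrt b)$. The fiber of $q_6$ at $y$ is
\[
\HH\perp\qf{\mu,-1}\otimes\qf{1,-b}\quad(i=1),\qquad\HH\perp\qf{1,\mu}\otimes\qf{1,-b}\quad(i=2).
\]
In both cases the second summand is similar to the norm form of $\beta_L$, so it is anisotropic.

We claim that over $F_{\fp_i}$ any two distinct isotropic line subbundles $\cO(-e)$ and $\cO(-e')$ of $\cE$ satisfy $e\equiv e'\pmod 2$. Their pairing is a section of $\cO(e+e')$. Over the local ring at a point $y$ of odd degree, write the form as $\xi\eta+Q(z)$, where $Q$ has anisotropic reduction and the first subbundle is spanned by $(1,0,0)$. Let $(\xi,\eta,z)$ generate the second. Up to a unit, the pairing is $\eta$. If $\eta$ is not a unit, then $z$ vanishes at $y$, so $\xi$ is a unit. Moreover $z\neq 0$ because the subbundles are distinct. Hence $\eta=-Q(z)/\xi$ is non-zero of even valuation. So the pairing is non-zero and has even order at every point of odd degree, which proves the claim.

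Over $F_{\fp_1}$ the vector $(\sqrt a,1,0,0,0,0)$ spans an isotropic subbundle with $e=0$. Over $F_{\fp_2}$ the vector $(0,0,0,0,\sqrt{ab},1)$ spans one with $e=1$. An isotropic vector over $F(t)$ would therefore give a subbundle whose degree is both even and odd. Hence $q_6$ is anisotropic.

\subsection{Dimension four}
We follow the idea of Witt's example (\cite{witt}). Let $\gamma=(g,h)$ be a quaternion algebra over $F$ ramified at $\fp_1$, $\fp_2$ and two further places. Put
\[
d=gt^2+h,\qquad q_4=\qf{1,-b,-\mu,b\mu d}.
\]
A $4$-dimensional form is isotropic if and only if it is isotropic over its discriminant extension. So $q_4$ is isotropic over a field $M\supset F(t)$ if and only if $M(\sqrt d)$ splits $\beta$. The field $F(t)(\sqrt d)$ is the function field of the conic of $\gamma$, and it splits only the classes $0$ and $\gamma$ of $\Br(F)$. Thus $q_4$ is anisotropic.

The field $F(t)_v(\sqrt d)$ splits $\gamma$, and we check that it splits $\beta$. If $v$ induces a place $\fp$ of $F$, this holds because $\beta$ equals $0$ or $\gamma$ over $F_\fp$. If $v$ is trivial on $F$, the residue field of $F(t)_v(\sqrt d)$ is a finite extension of $F$ that splits $\gamma$. Its local degrees above $\fp_1$ and $\fp_2$ are even, so it splits $\beta$, and Hensel's lemma finishes the proof. \qed

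\end{document}
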